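\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Fq}{{\mathbb F}_q}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\tors}{_{\text{tors}}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{conj}{Conjecture}

\begin{document}

\title[Torsion in Drinfeld Modules and Gonality]{Torsion in Drinfeld Modules of Any Rank Is at Most Quadratic in the Gonality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\phi$ be a non-isotrivial Drinfeld $A$-module of rank $r$ over the function field $L$ of a curve of gonality $\gamma$.
We prove that $\phi$ has at most $C\gamma^2$ torsion points over $L$, where $C$ depends only on $A$ and $r$.
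For $A=\Fq[T]$ one may take $C=q^{25r}$.
The constant field and the homomorphism $A\to L$ are arbitrary.
In particular, Poonen's uniform boundedness conjecture holds in every rank with a bound quadratic in the degree $d$.
We also prove a bound linear in the genus, and a bound $O(d\log d)$ for modules with everywhere potential good reduction.
These two are optimal up to logarithmic factors.
The bound $O(d\log\log d)$, known in rank~1, is not reached in higher rank.
\end{abstract}

\maketitle

\section{Conjectures and Results}
\label{results}

By Merel's theorem~\cite{merel}, the torsion of an elliptic curve over a number field is bounded in terms of the degree of the field.
Over function fields one can ask for more, since the degree may be replaced by the gonality, which does not refer to a base field.
Such bounds are known for non-isotrivial elliptic curves (see~\cite{poonengon}), and Looper and Yap~\cite{looperyap} recently proved them for traceless abelian varieties in characteristic~0.
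Here we prove a bound of this kind for Drinfeld modules, with an exponent independent of the rank.

Let $K$ be a global function field with constant field $\Fq$ of characteristic $p$, and let $A$ be the ring of elements of $K$ regular away from a fixed place $\infty$.
For a Drinfeld $A$-module $\phi$ over a field $L$, let $({}^\phi L)\tors$ be the module of its torsion points in $L$.
See~\cite{goss} for background.
In the following two conjectures, $A$ and $r$ are fixed, $L$ is an extension of $K$ of degree $d$, the map $A\to L$ is the inclusion, and $\phi$ has rank $r$.

\begin{conj}[Poonen~\cite{poonen}]
\label{uniform}
The number $\#({}^\phi L)\tors$ is bounded in terms of $d$.
\end{conj}

\begin{conj}[compare~{\cite[\S4.2]{breuer}}]
\label{sharp}
There is a constant $C$ such that $\#({}^\phi L)\tors\le Cd\log\log d$ whenever $d\ge3$.
\end{conj}

Poonen proved both for $r=1$, and showed that $d\log\log d$ cannot be improved~\cite[Theorems~1 and~8]{poonen}.
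In rank~2, the part of the torsion belonging to a fixed prime was bounded in terms of $d$ by Schweizer~\cite{schweizer} and by Cornelissen, Kato and Kool~\cite{ckk}.
The case $r=2$, $A=\Fq[T]$, $d=1$ has been treated through modular curves by P\'al~\cite{pal}, Armana~\cite{armana} and Sakamoto~\cite{sakamoto}, and is now settled.
In arbitrary rank, Ghioca~\cite{ghioca} and Ingram~\cite{ingram} gave bounds that depend on the bad reduction, and Breuer~\cite{breuer} proved the bound of Conjecture~\ref{sharp} with a constant depending on $\phi$.
Cases of Conjecture~\ref{sharp} with complex multiplication were announced in~\cite{bcpr}.

Our setting is wider.
A {\em function field} will mean the function field $L$ of a smooth projective geometrically integral curve over any field $k\supseteq\Fq$, together with any $\Fq$-algebra homomorphism $A\to L$, injective or not.
Its {\em gonality} is the least degree of a nonconstant element of $\overline kL$.
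A Drinfeld module over $L$ is {\em isotrivial} if it is isomorphic over $\overline L$ to one all of whose coefficients lie in $\overline k$.

\begin{theorem}
\label{gonality}
For fixed $A$ and $r$ there is a constant $C$ such that
$$\#({}^\phi L)\tors\le C\gamma^2$$
for every function field $L$ of gonality $\gamma$ and every non-isotrivial rank $r$ Drinfeld $A$-module $\phi$ over $L$.
If $A=\Fq[T]$, one may take $C=q^{25r}$.
\end{theorem}

Over an extension of $K$ of degree $d$, no Drinfeld module is isotrivial, and the gonality is at most $d$ times that of $K$.
So the following is a special case.

\begin{theorem}
\label{degree}
Conjecture~\ref{uniform} holds with the bound $Cd^2$, where $C$ depends only on $A$ and $r$.
\end{theorem}

This falls short of Conjecture~\ref{sharp}, which we do not prove.
The next two theorems do have the optimal exponent.

\begin{theorem}
\label{genus}
In the situation of Theorem~\ref{gonality}, if $L$ has genus $g$, then $\#({}^\phi L)\tors\le C(g+1)$, where $C$ depends only on $A$ and $r$.
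If $A=\Fq[T]$, one may take $C=q^{13r}$.
\end{theorem}

\begin{theorem}
\label{good}
In the situation of Conjecture~\ref{uniform}, let $f$ be the sum of the degrees over $\Fq$ of the places of $L$, not above $\infty$, at which $\phi$ fails to have potential good reduction.
Then $\#({}^\phi L)\tors\le C(d\log2d+f)$, where $C$ depends only on $A$ and $r$.
\end{theorem}

All the proofs use the same objects.
A finite submodule of dimension $n$ over $\Fq$ defines a vector $x\in L^n$, and the first $m$ Frobenius powers of $x$ span a vector bundle $\W_m$ on the underlying curve $X$.
For a general vector the degree of $\W_m$ grows like $q^m$ in absolute value, but for a torsion module it grows at most linearly.
Section~\ref{moore} studies these degrees and proves Theorem~\ref{good}.
Section~\ref{derivations} differentiates $x$ and proves Theorem~\ref{genus}.
For Theorem~\ref{gonality} we take $m$ near $n/2$ and compare the two pullbacks of $\W_m$ to $X\times X$, which have contact of order about $q^{n/2}$ along the diagonal.
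Section~\ref{multiplicities} does this when $A\to L$ is injective, and Section~\ref{moving} does it when the image of $A$ is constant.

Several ideas come from elsewhere.
Bounding gonality through multiplicities along a diagonal is the method of Hwang and To~\cite{hwangto} and of Bakker and Tsimerman~\cite{bt}, who use hyperbolic geometry where we use Frobenius.
Section~\ref{derivations} is modeled on the proofs of the $abc$ and Szpiro inequalities for function fields.
That a degenerate determinant produces an isogeny is familiar from the zero estimates of Masser and W\"ustholz.
The local estimates in Section~\ref{moore} are close to those of~\cite{ghioca} and~\cite{ingram}, and the case $f=0$ of Theorem~\ref{good} is an analogue of a theorem of Hindry and Silverman~\cite{hs}.

\section{Proofs using Moore determinants}
\label{moore}

We begin with reductions that remain in force through Section~\ref{moving}.
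Extend constants so that $k$ is algebraically closed.
Fix a nonconstant $T\in A$.
Restricting $\phi$ to $\Fq[T]$ preserves the torsion and multiplies $r$ and $d$ by $[K:\Fq(T)]$.
It also preserves non-isotriviality: if $\phi_T$ has coefficients in $k$, then the infinitely many torsion points of $\phi$ over $\overline L$ lie in $k$, and so do the coefficients of every $\phi_a$.
So we assume $A=\Fq[T]$, and write
$$\phi_T=a_0+a_1\tau+\cdots+a_r\tau^r,\qquad \theta=a_0,$$
where $\tau$ is the $q$-th power map.
Degrees of twisted polynomials are degrees in $\tau$.

It suffices to bound the size $q^n$ of a finite submodule $M$ of ${}^\phi L$ with $n>r$.
After rescaling, $1\in M$.
Let $F=k(M)$.
For a field $E\supseteq F$, an $\Fq$-basis of $M$ identifies $\Hom_{\Fq}(M,E)$ with $E^n$.
The ring $E\{\tau\}$ acts on this space through its action on $E$.
Precomposition with $\phi_T|_M$ is a linear operator $t$, defined over $\Fq$, which commutes with this action.
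For a subspace $S$, we write $\tau S$ for the span of the vectors $\tau s$ with $s\in S$; it has the same dimension as $S$.

Let $x\in F^n$ be the inclusion of $M$ in $F$.
Then $tx=\phi_Tx$.
A nonzero twisted polynomial of degree less than $n$ cannot vanish on $M$, so
$$W_j=\langle x,\tau x,\ldots,\tau^{j-1}x\rangle$$
has dimension $j$ for $0\le j\le n$.
It follows that the $a_i$ lie in $F$, and hence that $F\ne k$.
We will often use the following remark.

\begin{lemma}
\label{increments}
Let $S\subseteq E^n$ be a subspace containing $x$.
Put $S_0=0$ and $S_l=S+\tau S+\cdots+\tau^{l-1}S$.
Then the numbers $\dim S_{l+1}-\dim S_l$ are non-increasing, and are positive as long as $S_l\ne E^n$.
\end{lemma}

\begin{proof}
The image of $S_l/S_{l-1}$ under $\tau$ spans $S_{l+1}/S_l$, and $S_n$ contains $W_n$.
\end{proof}

The genus of $F$ is at most that of $L$.
The same holds for the gonality: if $u\in L$ is nonconstant, then some coefficient of its characteristic polynomial over $F$ is nonconstant, and has degree at most $\deg u$.
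From now on $X$ is the smooth projective curve with function field $F$, and $g$ and $\gamma$ are its genus and gonality.
For a point $v$ of $X$ put $\log|\alpha|_v=-\ord_v(\alpha)$.

Let $\W_j\subseteq\OO_X^n$ be the subbundle with generic fiber $W_j$, and put
$$h_j=-\deg\W_j,\qquad \omega_j=qh_{j-1}-h_j.$$
Thus $h_j\ge0$, $h_0=h_n=0$ and $h_1>0$.
The subbundle $\tau\W_{j-1}$ with generic fiber $\tau W_{j-1}$ is the Frobenius pullback of $\W_{j-1}$.
So $\omega_j$ is the degree of the line bundle $\W_j/\tau\W_{j-1}$.

Given $v$, choose a basis $b_n,b_{n-1},\ldots,b_1$ of $M$ in that order, taking $b_i$ of least absolute value outside the span of those already chosen.
Put $\lambda_i=\lambda_i(v)=\log|b_i|_v$.
Then $\lambda_1\ge\cdots\ge\lambda_n$, and every element of $b_i+\Fq b_{i+1}+\cdots+\Fq b_n$ has the same absolute value as $b_i$.

\begin{lemma}
\label{radii}
We have $\omega_j=-\sum_v\lambda_j(v)$.
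Hence $\omega_1\le\cdots\le\omega_n$, and $h_j\le\omega_n/(q-1)$ for all $j$.
Moreover, for every $v$ and $r\le j<n$,
\begin{equation}
\label{gap}
h_j\ge q^{j-r}\bigl(\lambda_1(v)-\lambda_{r+1}(v)\bigr).
\end{equation}
\end{lemma}

\begin{proof}
In the basis $(b_i)$, the Pl\"ucker coordinates of $W_j$ are the Moore determinants of the tuples $(b_{i_1},\ldots,b_{i_j})$ with $i_1<\cdots<i_j$.
Up to sign, such a determinant is the product, over $1\le l\le j$, of all elements of $b_{i_l}+\Fq b_{i_{l+1}}+\cdots+\Fq b_{i_j}$; see~\cite[\S1.3]{goss}.
The logarithm of its absolute value is therefore $\sum_lq^{j-l}\lambda_{i_l}$.
The largest absolute value of a Pl\"ucker coordinate does not depend on the basis of $M$, so
$$h_j=\sum_v\sum_{l\le j}q^{j-l}\lambda_l(v).$$
This gives the formula for $\omega_j$.
The upper bound follows from $h_j=\sum_{l>j}q^{j-l}\omega_l$ and $\omega_n=qh_{n-1}\ge0$.
Finally, the quotient of the Moore determinants of $(b_1,\ldots,b_j)$ and $(b_2,\ldots,b_{j+1})$ is a function of degree at most $h_j$.
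It has a pole of order $\sum_{l\le j}q^{j-l}(\lambda_l-\lambda_{l+1})$ at $v$, which gives~(\ref{gap}).
\end{proof}

\begin{lemma}
\label{concave}
For $2r\le j\le n$ we have $\omega_j\ge(q-1)\bigl(1-2/\lfloor j/r\rfloor\bigr)h_j$.
\end{lemma}

\begin{proof}
Let $r\le l\le n-r$.
The map $\W_l\oplus\W_l\to\W_{l+r}$ sending $(w,w')$ to $w+tw'$ is generically surjective.
By comparing ranks, its kernel is the subbundle $\{(-tw,w):w\in\W_{l-r}\}$.
Hence $h_{l+r}+h_{l-r}\le2h_l$.
Put $i=\lfloor j/r\rfloor$.
The sequence $h_{j-ir},\ldots,h_{j-r},h_j$ is concave and nonnegative, so
$$(1-1/i)h_j\le h_{j-r}=q^{-r}h_j+\sum_{l=1}^rq^{-l}\omega_{j-r+l}\le q^{-r}h_j+\frac{1-q^{-r}}{q-1}\,\omega_j.$$
Now use $1-q^{-r}\ge1/2$.
\end{proof}

If $P=\sum P_i\tau^i$ is a nonzero twisted polynomial over an algebraically closed non-archimedean field, then
\begin{equation}
\label{distance}
|P(\beta)|=\max_i|P_i|\dist(\beta,\ker P)^{q^i}.
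\end{equation}
Indeed, after translating $\beta$ we may assume that $0$ is a nearest root.
Then $|\beta-\zeta|=\max(|\beta|,|\zeta|)$ for every root $\zeta$, and~(\ref{distance}) follows from the multiplicativity of the Gauss norm.

Write $z^+=\max(z,0)$, and put
$$c_v=\min_{i\ge1,\ a_i\ne0}\frac{\log^+|\theta|_v-\log|a_i|_v}{q^i-1},\qquad H=-\sum_vc_v.$$

\begin{lemma}
\label{dynamics}
For every $v$ and $1\le j\le n-r$,
\begin{equation}
\label{decay}
(\lambda_{j+r}-c_v)^+\le(\lambda_j-c_v)^+/q.
\end{equation}
Moreover $h_j\ge q^{j-r}$ for $r\le j<n$.
\end{lemma}

\begin{proof}
At least $q^{r+1}$ elements of the span of $b_1,\ldots,b_{j+r}$ are mapped by $\phi_T$ into the span of $b_j,\ldots,b_n$.
Two of them have a nearest root of $\phi_T$ in common.
They differ by at least $|b_{j+r}|_v$, so one of them is at least that far from $\ker\phi_T$.
By~(\ref{distance}),
$$\lambda_j\ge\log|a_i|_v+q^i\lambda_{j+r}\qquad(0\le i\le r).$$
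Taking the $i$ that defines $c_v$ gives $\lambda_j-c_v\ge q^i(\lambda_{j+r}-c_v)$, and hence~(\ref{decay}).
If $\lambda_1=\lambda_{r+1}$ for every $v$, then taking $j=1$, $i=r$ and summing over $v$ gives $h_1\ge q^rh_1$, which is false.
So $\lambda_1-\lambda_{r+1}\ge1$ for some $v$, and we apply~(\ref{gap}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{good}]
Here $\theta=T$.
Put $e_v=\log^+|T|_v$, so that $\sum_ve_v\le d$.
Choose a nonzero $a\in A$ of degree at most $n$ that kills $M$.
If $\epsilon\ge0$ and $\log|\beta|_v\le c_v-\epsilon$, then
$$\log|\phi_T(\beta)-T\beta|_v\le\log|\beta|_v+e_v-\epsilon.$$
So if $\log|\beta|_v=c_v-ne_v-\epsilon$, induction on $i\le n$ gives
$$\log|\phi_{T^i}(\beta)-T^i\beta|_v\le\log|\beta|_v+ie_v-\epsilon.$$
When $\epsilon>ne_v-\log|a|_v$, this implies $|\phi_a(\beta)-a\beta|_v<|a\beta|_v$, so that $\beta\notin M$.
Therefore $\lambda_n\ge c_v-2ne_v+\log|a|_v$.
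Summing over $v$ gives $\omega_n\le H+2nd$.

At a finite place of potential good reduction, $\lambda_1\le c_v$, since in a good model $c_v=0$ and torsion points are integral.
There are at most $d+f$ other points $v$.
At each of them,~(\ref{decay}) and~(\ref{gap}) with $j=n-1$ give
$$\lambda_1-c_v\le2(\lambda_1-\lambda_{r+1})\le2q^{r-n}\omega_n.$$
Hence $H\le h_1+H=\sum_v(\lambda_1-c_v)\le2(d+f)q^{r-n}\omega_n$.
Since $\omega_n=qh_{n-1}\ge q^{n-r}$, we conclude that
$$q^{n-r}\le2(d+f)+2nd.$$
So either $q^{n-r}\le4f$ or $q^{n-r}\le4(n+1)d$, and the theorem follows.
\end{proof}

\section{Proofs using derivations}
\label{derivations}

Fix $u\in F$ of degree $\gamma$.
By minimality it is not a $p$-th power, so $F/k(u)$ is separable.
Let $\partial=d/du$ act on $F^n$ coordinatewise.
Then $\partial x\ne0$, because $M$ generates $F$.
Differentiating $tx=\phi_Tx$ gives
\begin{equation}
\label{derivative}
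t\,\partial x=\theta\,\partial x+\eta x,\qquad\text{where }\eta=\sum_i(\partial a_i)\tau^i.
\end{equation}

\begin{prop}
\label{abc}
If $12r\le j<n-r$, then $2g-2\ge h_j/4$.
\end{prop}

\begin{proof}
First, $\partial x\notin W_{j+1}$.
Otherwise $\partial x=Rx$ with $\deg R\le j$.
By~(\ref{derivative}), $R\phi_T-\theta R-\eta$ vanishes on $M$.
It has degree less than $n$, so it is zero, and comparing degrees shows that $R$ is a scalar.
Evaluating at $1\in M$ gives $R=0$, a contradiction.

Next, $\tau\partial x\notin W_{j+1}$.
Otherwise $\tau\partial x=Rx$ with $\deg R\le j$.
Differentiating gives $R_0\partial x\in W_{j+1}$, so $R_0=0$.
Then $\tau\partial x\in\tau W_j$, which forces $\partial x\in W_j$.

Let $\NN$ be the line subbundle of $\OO_X^n/\W_j$ generically spanned by $\partial x$.
Differentiation induces a nonzero $\OO_X$-linear map $\W_j\to\NN\otimes\Omega^1_X$ that kills $\tau\W_{j-1}$.
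Hence $\omega_j\le\deg\NN+2g-2$.
The Frobenius pullback of $\NN$ lies in $\OO_X^n/\tau\W_j$, and we have just seen that it injects into $\OO_X^n/\W_{j+1}$.
Subsheaves of $\OO_X^n$ have degree at most $0$, so $q\deg\NN\le h_{j+1}=qh_j-\omega_{j+1}$.
By Lemmas~\ref{radii} and~\ref{concave},
$$2g-2\ge(1+1/q)\omega_j-h_j\ge\bigl(\tfrac56(q-1/q)-1\bigr)h_j\ge h_j/4.$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{genus}]
We may assume $n>13r$.
Proposition~\ref{abc} and Lemma~\ref{dynamics}, with $j=n-r-1$, give $q^n\le8q^{2r+1}(g-1)$.
\end{proof}

\section{Proofs using multiplicities along the diagonal}
\label{multiplicities}

Let $p_1,p_2$ be the projections of $X\times X$, and let $\Delta$ be the diagonal.
Let $Y$ be the pullback of the diagonal of ${\mathbb P}^1\times{\mathbb P}^1$ under $u\times u$.
This divisor is nef, and it is reduced since $u$ is separable.
Write $Y=\Delta+Y'$.
Then
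\begin{equation}
\label{hurwitz}
\Delta\cdot Y'=2\gamma+2g-2.
\end{equation}

In this section $\theta$ is transcendental over $\Fq$, and $m\ge1$ satisfies $2m+r-1\le n$.
The exterior product gives a section $s$ of
$$p_1^*(\det\W_m)^{-1}\otimes p_2^*(\det\W_m)^{-1}\otimes\textstyle\bigwedge^{2m}\OO^n.$$
We will compute its order of vanishing along each component $\Gamma$ of $Y$.

Regard $F$ as a subfield of $k(\Gamma)$ through $p_2$, and let $\sigma:F\to k(\Gamma)$ be the embedding given by $p_1$.
Let $E$ be an algebraic closure of $k(\Gamma)$.
Put $y=\sigma x$, and let $\phi'$ be the image of $\phi$ under $\sigma$, so that $ty=\phi'_Ty$.
A {\em relation} is a pair $(P,Q)\in E\{\tau\}^2$ with $Px=Qy$, and its degree is $\max(\deg P,\deg Q)$.
Fix a nonzero relation $(P,Q)$ of least degree $\rho$.
Since $x(1)=y(1)=1$ and $M$ generates $F$, we have $\rho=0$ if and only if $\Gamma=\Delta$.

Let $U_l\subseteq E^n$ be spanned by the vectors $\tau^ix$ and $\tau^iy$ with $0\le i<l$.
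By Lemma~\ref{increments},
$$\dim U_l=\min(2l,\ l+\rho,\ n).$$
Counting dimensions, we see that every relation of degree less than $n-\rho$ is a left multiple of $(P,Q)$.

\begin{lemma}
\label{zero}
Suppose $\rho<m$.
Then $P$ has nonzero constant term, and the vectors $\tau^i\partial x$ with $0\le i<m-\rho$ are linearly independent modulo $U_m$.
\end{lemma}

\begin{proof}
Both $P$ and $Q$ are nonzero, since $\rho<n$.
Applying $t$ to $Px=Qy$ gives a relation of degree $\rho+r<n-\rho$.
Hence
\begin{equation}
\label{isogeny}
P\phi_T=\psi P,\qquad Q\phi'_T=\psi Q
\end{equation}
for some $\psi\in E\{\tau\}$.
If the lowest terms of $P$ and $Q$ have degrees $i$ and $i'$, then the constant term of $\psi$ is $\theta^{q^i}=(\sigma\theta)^{q^{i'}}$.
This forces $i=i'$.
That is clear if $\theta\in k$.
Otherwise $\theta$ and $\sigma\theta$ have the same positive degree on $\Gamma$, because $\sigma u=u$ implies that the two projections of $\Gamma$ have equal degree.
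If $i>0$, taking $q$-th roots would lower $\rho$.
So $i=i'=0$.
By~(\ref{isogeny}), the kernel of $Q$ is a finite submodule for $\phi'$, so $\phi'_b\in E\{\tau\}Q$ for some nonzero $b\in A$.

Suppose the second assertion fails.
Take a monic $G\in E\{\tau\}$ of least degree $j<m-\rho$ with $G\partial x\in U_m$.
Let $N$ be the span of the $\tau^i\partial x$ with $i<j$, so that $\dim(U_m+N)=m+\rho+j\le n-r$.
Since $\tau N\subseteq U_m+N$, Lemma~\ref{increments} applied to $U_m+N$ gives
$$\dim(U_{m+r}+N)\ge m+\rho+j+r=\dim U_{m+r}+j.$$
So the $\tau^i\partial x$ with $i<j$ remain independent modulo $U_{m+r}$.
Applying $t-\theta^{q^j}$ to $G\partial x$ and using~(\ref{derivative}), we get $(G\theta-\theta^{q^j}G)\partial x\in U_{m+r}$.
The polynomial in parentheses has degree less than $j$, so it is zero.
As $\theta$ is transcendental, $G=\tau^j$.

Write $\tau^j\partial x=Rx-R'y$ with $R$ and $R'$ of degree less than $m$.
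Applying $t-\theta^{q^j}$ shows that
\begin{equation}
\label{pair}
\bigl(R\phi_T-\theta^{q^j}R-\tau^j\eta,\ \ R'\phi'_T-\theta^{q^j}R'\bigr)
\end{equation}
is a relation of degree less than $m+r\le n-\rho$.
It is therefore a left multiple of $(P,Q)$.
The left ideal $E\{\tau\}Q$ is stable under right multiplication by $\phi'_T$, and modulo this ideal $R'\phi'_T\equiv\theta^{q^j}R'$.
Thus $0\equiv R'\phi'_b\equiv b(\theta^{q^j})R'$, and so $R'=R''Q$ for some $R''$.

Replace $(R,R')$ by $(R-R''P,0)$.
By~(\ref{isogeny}), the pair~(\ref{pair}) is still a left multiple of $(P,Q)$.
Its second entry is now zero, so its first entry is too.
Thus
$$\tau^j\partial x=Rx,\qquad R\phi_T-\theta^{q^j}R=\tau^j\eta.$$
Comparing highest and lowest terms in the second equation shows that $R=c\tau^j$ for some $c\in E$.
Evaluating the first equation at $1\in M$ gives $c=0$.
Then $\partial x=0$, a contradiction.
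\end{proof}

\begin{lemma}
\label{order}
The order of $s$ along $\Gamma$ is $0$ if $\rho\ge m$, and is $1+q+\cdots+q^{m-\rho-1}$ if $\rho<m$.
\end{lemma}

\begin{proof}
Put $Z=p_2^*u-p_1^*u$.
The completed local ring of $X\times X$ at the generic point of $\Gamma$ is $k(\Gamma)[[Z]]$, in such a way that $p_1^*x=y$ and $p_2^*x=\tilde x=x+Z\partial x+\cdots$.
We want the order of the exterior product of the $2m$ vectors $\tau^iy$, $\tau^i\tilde x$ with $0\le i<m$.
If $\rho\ge m$, they are independent modulo $Z$.
Otherwise, an invertible linear substitution over $E$ replaces them by $m+\rho$ vectors that reduce to a basis of $U_m$, together with
$$\tau^i(P\tilde x-Qy)=Z^{q^i}\bigl(P_0^{q^i}\tau^i\partial x+O(Z)\bigr),\qquad 0\le i<m-\rho.$$
Now apply Lemma~\ref{zero}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{gonality} when $\theta$ is transcendental over $\Fq$]
We may assume $n\ge25r$.
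Take $m=\lfloor(n-r+1)/2\rfloor$, so that $12r\le m<n-r$.
Let $D$ be the divisor of a general $k$-linear combination of the coordinates of $s$.
Write
$$D=\mu\Delta+\sum_\Gamma\mu_\Gamma\Gamma+D',$$
where $\Gamma$ runs over the components of $Y'$, and $D'$ is effective and has no component in common with $Y$.
By Lemma~\ref{order}, $\mu-\mu_\Gamma\ge q^{m-1}$ for every $\Gamma$.
Since $Y$ is nef, $\Gamma\cdot Y'\ge-\Gamma\cdot\Delta$.
The curve $Y'$ has degree $\gamma-1$ over each factor, so
$$2(\gamma-1)h_m=D\cdot Y'\ge\sum_\Gamma(\mu-\mu_\Gamma)\,\Gamma\cdot\Delta\ge q^{m-1}\,\Delta\cdot Y'.$$
By~(\ref{hurwitz}) and Proposition~\ref{abc}, $\Delta\cdot Y'\ge h_m/4$, and $h_m>0$ by Lemma~\ref{dynamics}.
Hence $q^{m-1}\le8\gamma$, and
$$q^n\le q^{2m+r}\le64q^{r+2}\gamma^2\le q^{25r}\gamma^2.$$
\end{proof}

\section{Proofs using a moving linear system}
\label{moving}

Lemma~\ref{zero} can fail when $\theta$ is algebraic over $\Fq$, and higher derivatives are then needed.
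Instead of computing multiplicities, we construct a rational map of small degree on $X\times X$ whose restriction to $\Delta$ factors through a high power of Frobenius.
The following proposition holds for every $\theta$.

\begin{prop}
\label{compress}
Suppose $\max(3r,n/2)\le m<n-r$, and put $\ell=n-r-m$.
Then $q^\ell h_{m-\ell}\le2\gamma h_m$.
\end{prop}

Fix such an $m$.
Let $\partial_b$, for $b\ge0$, be the Hasse derivatives of $F$ with respect to $u$.
They satisfy the Leibniz rule and $\partial_b\partial_c=\binom{b+c}{b}\partial_{b+c}$.
Also $\partial_b(\alpha^q)$ equals $(\partial_{b/q}\alpha)^q$ if $q\mid b$, and is zero otherwise.
Applying $\partial_b$ to $tx=\phi_Tx$ gives, for $b\ge1$,
\begin{equation}
\label{hasse}
t\,\partial_bx\in\theta\,\partial_bx+\sum_{c<b}\sum_{i=0}^rF\tau^i\partial_cx.
\end{equation}
Let $S^a_l\subseteq F^n$ be the span of the $\tau^i\partial_bx$ with $0\le i<l$ and $0\le b<a$.
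Call $a\ge1$ {\em small} if $\dim S^a_m<n-r$.
For instance, $1$ is small.
If $a$ is small, then $\dim S^a_m<2m$, so Lemma~\ref{increments} gives
\begin{equation}
\label{one}
\dim S^a_{l+1}=\dim S^a_l+1\qquad(l=m-1,\ m).
\end{equation}

\begin{lemma}
\label{top}
Let $S\subseteq F^n$ be a subspace of dimension less than $n-r$ containing $x$, and put $S^{[l]}=S+\tau S+\cdots+\tau^lS$.
Suppose that $\dim S^{[1]}\le\dim S+1$ and $tS\subseteq S^{[r]}$.
If $S$ contains $S^a_1$ and $W_l$, then it contains $S^a_l$.
\end{lemma}

\begin{proof}
By Lemma~\ref{increments}, $\dim S^{[i]}=\dim S+i$ for $i\le r+1$.
Let $z$ be the first of the vectors $x,\tau x,\ldots$ that is not in $S$.
Then $\tau^iz$ spans $S^{[i+1]}/S^{[i]}$ for $0\le i\le r$.
Now $tz$ is a combination of $z,\ldots,\tau^rz$ with nonzero last coefficient, so $tz\notin S^{[r]}$.
Consequently, any $z'\in S^{[1]}$ with $tz'\in S^{[r]}$ lies in $S$.

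We show that $z'=\tau^i\partial_bx$ lies in $S$ for $i<l$ and $b<a$, by induction on $i+b$.
This is given if $i=0$ or $b=0$.
Otherwise the inductive hypothesis gives $z'\in\tau S$, and together with~(\ref{hasse}) it gives $tz'\in S^{[r]}$.
\end{proof}

\begin{lemma}
\label{bottom}
Let $a\ge1$ be a power of $p$, and suppose that $c=ia$ is small, where $1\le i\le p$.
Then $S^c_{l+1}=Fx\oplus\tau S^c_l$ for $l=m-1,m$.
If $i<p$, then also $S^{c+a}_1\subseteq S^c_m+F\partial_ax$.
\end{lemma}

\begin{proof}
If $b<a$, $b'<c$ and $b+b'\ge c$, then $\binom{b+b'}{b}\equiv0\pmod p$.
So $S^c_l$ is stable under $\partial_b$ for $b<a$, and $\tau S^c_l$ is stable under $\partial_b$ for $b<qa$.
If $x$ were in $\tau S^c_l$, we would get $S^c_{l+1}=\tau S^c_l$, contrary to~(\ref{one}).
This proves the first assertion.

Applying $\partial_a$ to $S^c_m=Fx\oplus\tau S^c_{m-1}$ gives $\partial_aS^c_m\subseteq S^c_m+F\partial_ax$.
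For $c\le b<c+a$ we have $\partial_a\partial_{b-a}=i\,\partial_b$, and the second assertion follows.
\end{proof}

\begin{lemma}
\label{choice}
There is a small $a$ such that $S=S^a_m$ and $w=\partial_ax$ have the following properties:
\begin{enumerate}
\item $S^a_{m+1}=Fx\oplus\tau S=S\oplus F\tau^mx$.
\item The vectors $\tau^iw$ with $0\le i<n-r-\dim S$ are linearly independent modulo $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that every power of $p$ is small.
For a large power $a$, the space $S^a_m$ is then stable under all the $\partial_b$.
Its basis in reduced echelon form is killed by all $\partial_b$ with $b>0$, so it is defined over $k$.
The same then holds for $\tau S^a_m$ and $S^a_{m+1}$.
By Lemma~\ref{bottom}, $\W_{m+1}/\tau\W_m$ has a nonzero map to the trivial line bundle defined by $S^a_{m+1}/\tau S^a_m$.
But $\omega_{m+1}>0$ by Lemmas~\ref{concave} and~\ref{dynamics}, a contradiction.

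So let $a$ be the largest small power of $p$.
Lemma~\ref{top} applies to $S$, by~(\ref{hasse}) and~(\ref{one}).
If $\tau^mx\in S$, it gives $S^a_{m+1}=S$, contrary to~(\ref{one}).
With Lemma~\ref{bottom}, this proves the first property.

Let $j\ge0$ be least such that $\tau^jw$ lies in $S'=S+\sum_{i<j}F\tau^iw$.
If the second property fails, then $\dim S'<n-r$, and in particular $j<m$.
We have $S'+\tau S'=S'+S^a_{m+1}$, and $tS'\subseteq S'+S^a_{m+r}$ by~(\ref{hasse}).
So Lemma~\ref{top} applies to $S'$.
Suppose $S^{ia}_m\subseteq S'$ with $1\le i<p$, as is true for $i=1$.
Then $ia$ is small, so $S^{(i+1)a}_1\subseteq S'$ by Lemma~\ref{bottom}, and $S^{(i+1)a}_m\subseteq S'$ by Lemma~\ref{top}.
By induction $pa$ is small, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{compress}]
Take $a$, $S$ and $w$ as in Lemma~\ref{choice}.
Put $j=n-r-\dim S$, so that $\dim S/W_m=\ell-j$.
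Choose a coordinate subspace $B$ with
$$F^n=S\oplus Fw\oplus\cdots\oplus F\tau^{j-1}w\oplus B.$$
Over the function field of $X\times X$, consider the subspace
$$I=p_2^*W_m\cap(p_1^*W_m+B).$$
It has dimension at least $m-\ell$.
We claim that its specialization at the generic point of $\Delta$ is $\tau^\ell W_{m-\ell}$.
Specialization preserves dimension, so it suffices to prove that it is contained in $\tau^\ell W_{m-\ell}$.

The completed local ring at that point is $F[[Z]]$, with $p_1^*x=x$ and $p_2^*x=\tilde x=\sum_bZ^b\partial_bx$.
We use the $Z$-adic absolute value.
A nonzero vector in the specialization has the form $\overline Qx$, where $Q=\sum_{i<m}Q_i\tau^i\in F[[Z]]\{\tau\}$ has nonzero reduction $\overline Q$, and $Q\tilde x$ lies in the $F((Z))$-span of $W_m+B$.
Write
$$\tilde x-x=\xi+Z^aw+\xi',\qquad\xi=\sum_{0<b<a}Z^b\partial_bx.$$
Then
\begin{equation}
\label{congruence}
Q\xi+\sum_{i<m}Q_iZ^{aq^i}\tau^iw+Q\xi'\equiv0\pmod{W_m+B}.
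\end{equation}
Put $\epsilon=|Z|^a$ and $\nu=\max_i|Q_i|\epsilon^{q^i}$.
The vector $Q\xi'$ has norm less than $\nu$, and $Q\xi$ vanishes modulo $S$.
Since $w,\ldots,\tau^{j-1}w$ are independent modulo $S+B$, it follows from~(\ref{congruence}) that the maximum defining $\nu$ is attained at some $i\ge j$.
So $Q$ has at least $q^j$ roots, counted with multiplicity, in the closed disc of radius $\epsilon$ about $0$.

We now find more such discs.
Extend scalars to an algebraic closure $E$ of $F$.
By the first property in Lemma~\ref{choice}, the inclusion and $\tau$ both induce bijections $S/W_m\to S^a_{m+1}/W_{m+1}$.
Composing the second with the inverse of the first gives a bijective $q$-linear operator on $S/W_m$.
By Lang's theorem, such an operator has a basis of fixed vectors.
Taking coordinates in this basis, we get a linear map $\pi:E^n\to E^{\ell-j}$ which kills $W_m+B$, is surjective on $S$, and satisfies
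$$\pi(\tau^i\partial_bx)=\tau^i\pi(\partial_bx)\qquad(i<m,\ b<a).$$
The $\ell-j$ coordinates of $\pi(\xi)$ are polynomials in $Z$ of degree less than $a$, without constant term.
They are linearly independent over $\Fq$, because an $\Fq$-rational linear form that kills every $\pi(\partial_bx)$ with $b<a$ kills $\pi(S)$.
Let $\Lambda$ be their $\Fq$-span.

Since $\pi(Q\xi)=Q\pi(\xi)$, equation~(\ref{congruence}) gives $|Q(\beta)|\le\nu$ for all $\beta\in\Lambda$.
By~(\ref{distance}), the closed disc of radius $\epsilon$ about $\beta$ contains a root of $Q$.
By additivity it contains at least $q^j$ roots.
These $q^{\ell-j}$ discs are disjoint and lie in the open unit disc.
So $Q$ has at least $q^\ell$ roots there, and $\overline Q$ has no term of degree less than $\ell$.
This proves the claim.

In particular $\dim I=m-\ell$, so the intersection defining $I$ is transverse.
The Pl\"ucker coordinates of $I$ are then $k$-bilinear expressions in those of $p_1^*W_m$ and $p_2^*W_m$.
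Thus they are sections of $p_1^*(\det\W_m)^{-1}\otimes p_2^*(\det\W_m)^{-1}$.
Let $D$ be the moving part of the linear system they span.
Since $Y$ is nef, $D\cdot Y\le2\gamma h_m$.
Since $D$ has no fixed component, $D\cdot Y'\ge0$.
By the claim, the restricted system on $\Delta$ defines the Pl\"ucker map of $\tau^\ell\W_{m-\ell}$.
Therefore
$$q^\ell h_{m-\ell}\le D\cdot\Delta\le D\cdot Y\le2\gamma h_m.$$
\end{proof}

\begin{lemma}
\label{flat}
If $\theta\in k$ and $3r\le j<n$, then $h_l\le8h_j$ for all $l$.
\end{lemma}

\begin{proof}
The product formula for $a_r$ gives $H\ge0$.
Let $a\in A$ be nonzero and kill $M$, and let $\alpha\tau^e$ be the lowest term of $\phi_a$.
Put
$$\delta_v=-q^{-e}\bigl(\log|\alpha|_v+(q^e-1)c_v\bigr),$$
so that $\sum_v\delta_v=(1-q^{-e})H\le H$.
We claim that $\delta_v\ge0$ and $\lambda_n\ge c_v-\delta_v$.
To check this, rescale over an extension of the completion so that $c_v=0$.
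Then $\phi_T$ and $\phi_a$ have integral coefficients, so $\delta_v\ge0$.
If $0<|\beta|_v^{q^e}<|\alpha|_v$, the lowest term of $\phi_a(\beta)$ dominates, so $\beta\notin M$.
This proves the claim.

Summing over $v$ gives $\omega_n\le2H$, so $h_l\le2H/(q-1)$ for all $l$.
Moreover
$$\sum_v(\lambda_1-c_v)^+\le\sum_v(\lambda_1-c_v+\delta_v)\le h_1+2H\le4H.$$
Three applications of~(\ref{decay}) give $\omega_{3r+1}\ge H-4H/q^3\ge H/2$.
Hence $h_j\ge\omega_{j+1}/q\ge H/(2q)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{gonality} when $\theta\in k$]
This includes every case not treated in Section~\ref{multiplicities}.
Again assume $n\ge25r$.
Take $m=\lceil n/2\rceil+r$ in Proposition~\ref{compress}.
Then $\ell=\lfloor n/2\rfloor-2r$ and $m-\ell\ge3r$.
Since $h_{m-\ell}>0$, Lemma~\ref{flat} gives $q^\ell\le16\gamma$.
Therefore $q^n\le256q^{4r+1}\gamma^2\le q^{25r}\gamma^2$.
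\end{proof}

\section{Examples}
\label{examples}

Let $A=\Fq[T]$ and $L=\overline{\mathbb F}_q(u)$, and send $T$ to any nonconstant rational function of $u$.
By Theorem~\ref{genus}, a rank $r$ Drinfeld module over $L$ has at most $q^{13r}$ torsion points, however large the degree of that function is.
Exponential dependence on $r$ is necessary, since any $r$-dimensional $\Fq$-subspace of $L$ is the kernel of some $\phi_T$, as observed in~\cite{poonen}.
Isotrivial modules must be excluded, because if the coefficients of $\phi$ lie in $\overline{\mathbb F}_q$, then every element of $\overline{\mathbb F}_q$ is torsion.

The field generated over $\Fq(T)$ by the $q^n$ points of $T^n$-torsion of the Carlitz module has genus less than $nq^n$.
So Theorem~\ref{genus} is optimal up to a factor $\log g$.

Finally, let $K'/K$ be an extension of degree $r$ with a single place above $\infty$, and let $A'$ be the integral closure of $A$ in $K'$.
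A rank~1 Drinfeld $A'$-module is a rank $r$ Drinfeld $A$-module with everywhere potential good reduction.
By~\cite[Theorem~8]{poonen}, for infinitely many $d$ some such module has at least a constant times $d\log\log d$ torsion points over a field of degree $d$.
So in every rank the case $f=0$ of Theorem~\ref{good} is optimal up to a logarithmic factor, and the best exponent in Theorems~\ref{gonality} and~\ref{degree} lies between $1$ and $2$.

\section{Bounds nearly linear in the degree}
\label{linear}

We close by indicating why these proofs do not give Conjecture~\ref{sharp}.
Both arguments on $X\times X$ place two spaces of Frobenius powers inside a space of dimension $n$.
This forces $m\le n/2$ in Section~\ref{multiplicities} and $\ell\le n/2$ in Section~\ref{moving}, so the resulting lower bound for the gonality has order $q^{n/2}$ rather than $q^n$.

Theorems~\ref{genus} and~\ref{good} do restrict the remaining cases.
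If $\#({}^\phi L)\tors/(d\log2d)$ tends to infinity along a sequence of pairs $(L,\phi)$ with $A$ and $r$ fixed, then so do both $g/(d\log2d)$ and $f/(d\log2d)$.
We do not know how to exclude such a sequence.

\end{document}
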